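\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{condition}[theorem]{Condition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\vt}{\vartheta}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sV}{\mathsf V}
\newcommand{\sJ}{\mathsf J}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\begin{document}

\title{Exit distributions for random walks in weak random environments:\\ dimension two and optimal rates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the exit law from a ball of radius $L$ for a random walk in an i.i.d.\ environment on $\Z^d$ close to that of simple random walk. The law of the environment is only assumed invariant under $x\mapsto-x$. We show that the exit law approaches that of a homogeneous walk in every dimension $d\ge2$, including the critical dimension two. The rate is $(\log L)^{-1/2}$ for $d=2$, $L^{-1/2}$ for $d=3$ and $L^{-1+o(1)}$ for $d\ge4$, and these rates are optimal. For $d\ge 3$ the same powers govern the variational distance after smoothing at any smaller scale. For isotropic planar environments we also find the leading fluctuation of the mean exit point, which is Gaussian with a universal variance.
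\end{abstract}

\section{Introduction}

Let $\mathcal P_\varepsilon$, $0<\varepsilon<1/2d$, be the set of probability vectors $(q(e))_{|e|=1}$, indexed by the unit vectors of $\Z^d$, whose entries are within $\varepsilon$ of $1/2d$. An environment $\omega=(\omega_x)_{x\in\Z^d}$ consists of independent vectors with a common law $\mu$; its law is $\PP$. The random walk in random environment (RWRE) $(X_n)$ jumps from $x$ to $x+e$ with probability $\omega_x(e)$. We write $P_{\omega,x}$ and $E_{\omega,x}$ for its law and expectation given $\omega$. Our standing assumption is the following.

\begin{condition}\label{cond}
$\mu(\mathcal P_\varepsilon)=1$, and $\mu$ is invariant under $(q(e))_e\mapsto(q(-e))_e$.
\end{condition}

Call $\mu$ isotropic if it is invariant under all lattice isometries. For isotropic $\mu$, small $\varepsilon$ and $d\ge3$, Bricmont and Kupiainen \cite{BK} proved a quenched central limit theorem. Sznitman and Zeitouni \cite{SZ} treated the analogous diffusions. Bolthausen and Zeitouni \cite{BZ} gave a local limit theorem for the exit law in the setting of \cite{BK}: after smoothing at a large fixed scale $t$, its variational distance to the exit law of simple random walk is small. Baur and Bolthausen \cite{BB} completed some of the arguments of \cite{BZ} and weakened isotropy to invariance under the $d$ coordinate reflections; see also \cite{Baur}. In \cite{BZ,BB} the rates in $L$ are logarithmic, and no rate in $t$ is stated. For isotropic diffusions, Fehrman \cite{F1,F2} obtained an algebraic rate with a small exponent. Condition \ref{cond} is weaker than all these symmetry assumptions. It appears in \cite{BSZ}, for a special class of high-dimensional environments.

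All of these works need $d\ge3$, where the disorder shrinks by a power of the scale. In dimension two it is scale invariant to first order. Formal calculations \cite{Luck,DL,Fisher} predict that it decays logarithmically. As far as we know, Brownian exit laws in the plane were known only under structural assumptions, such as vanishing local drift \cite{Lawler} or reversibility. The planar results of \cite{CHT,ABK} concern divergence-free drifts with long-range correlations.

We treat all $d\ge2$ under Condition \ref{cond} and obtain optimal rates (Theorems \ref{main} and \ref{sharp}). We do not control exit times, so we do not prove an invariance principle. For $d\ge4$ our upper bound loses an arbitrarily small power.

The induction of \cite{BZ} smooths the exit law at its endpoint. We smooth at the starting point instead, and propagate an approximate mean value property of the harmonic functions of the RWRE. The error is then measured in the variational norm with no loss of regularity, and one step of the induction is an explicit polynomial map. In the plane we compute this map to third order and find that the variance of the effective drift decreases.

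Several ideas are borrowed. The division into good and bad regions goes back to \cite{BK}. The use of a single bad region, and of steps that shrink near the boundary, comes from \cite{BZ}. The scale-dependent reference walk comes from \cite{BB}. Our truncated Green functions are in the spirit of \cite{BGM}, and harmonic approximation is a standard theme in quantitative homogenization \cite{AS}. The leading term of the planar recursion is the one predicted in \cite{Luck,DL,Fisher}.

Section \ref{s2} states the results and the induction step, and Section \ref{s3} collects preliminaries. The induction step is proved in Section \ref{s4}, with the additional planar estimates in Section \ref{s5}, and is iterated in Section \ref{s6}. Sections \ref{s7} and \ref{s8} prove the two theorems. Standard random walk estimates are proved in the appendix.

\section{Basic notation and main results}\label{s2}

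\noindent\textbf{Sets and kernels:} Let $V_L(x)=\{y\in\Z^d:|y-x|\le L\}$, $V_L=V_L(0)$ and $d_L(x)=L-|x|$. A kernel $F$ acts by $Fu(x)=\sum_yF(x,y)u(y)$, and $\|F\|(x)=\sum_y|F(x,y)|$. Functions act by convolution, and $\nabla$ is the forward difference. For a random object $F$ put $\bar F=\E F$ and $F^\circ=F-\bar F$. The norm of $L^q(\PP)$ is $\|\cdot\|_q$.

\medskip\noindent\textbf{Reference walks:} Let $\mathcal A$ be the set of symmetric matrices $a$ with $\tr a=d$ and $|a-I|\le c_0$. Here $|\cdot|$ is the largest absolute value of an entry, and $c_0\le1/2d$ is a small constant fixed later. Put
\[
\Delta_au(x)=\sum_yw_a(y)\big(u(x+y)+u(x-y)-2u(x)\big),
\]
where $w_a(e_i\pm e_j)=(a_{ij})^\pm$ for $i<j$, $w_a(e_i)=a_{ii}-\sum_{j\ne i}|a_{ij}|$, and $w_a=0$ otherwise. On cubic polynomials $\Delta_a=\sum a_{ij}\partial_i\partial_j$. The $a$-walk is the continuous-time walk generated by $\Delta_a$. For $a=I$ it is simple random walk.

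\medskip\noindent\textbf{The random environment:} Let $\Gamma\ni-I$ be the group of lattice isometries preserving $\mu$. The exit time from $V$ is $\tau_V$, and $\Pi_V$, $\pi_V$ are the exit kernels of the RWRE and of the $a$-walk. We write $\tau_L,\Pi_L,\pi_L$ when $V=V_L$. A function $u$ is $\omega$-harmonic in $V$ if $u(x)=\sum_e\omega_x(e)u(x+e)$ on $V$. Define
\[
D_{L,t}=\sup\big\{|\Pi_Lf(x)-\pi_Lf(x)|:\ x\in V_{L/2},\ |f|\le1,\ \operatorname{Lip}f\le1/t\big\}.
\]
Up to a constant, $D_{L,t}$ bounds the variational distance between the two exit laws after convolution with a smooth kernel of width $t$. The smoothing kernel of \cite{BZ,BB} has Lipschitz constant $Ct^{-1}\log t$ in the variational norm, so the distance used there is at most $CD_{L,t/\log t}$. Set
\[
\psi(r)=(\log 2r)^{-1/2}\ \ (d=2),\qquad \psi(r)=r^{-1/2}\ \ (d=3),\qquad \psi(r)=r^{-\theta}\ \ (d\ge4),
\]
where $\theta\in[1/2,1)$ is arbitrary.

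\begin{theorem}\label{main}
Let $d\ge2$. There is $\varepsilon_0=\varepsilon_0(d)>0$ such that, under Condition \ref{cond} with $\varepsilon\le\varepsilon_0$, there is a $\Gamma$-invariant $a\in\mathcal A$ for which the following hold for all $q<\infty$, all $\theta$, and $1\le t\le L$.
\begin{enumerate}
\item[a)] If $d=2$, then $\|D_{L,t}\|_q\le C_q\,\psi(t)\log(2L/t)$.
\item[b)] If $d\ge3$, then $\|(D_{L,t}-C\psi(t))^+\|_q\le C_q\,\psi(L)$.
\item[c)] For $\PP$-a.e.\ $\omega$, the law of $X_{\tau_L}/L$ under $P_{\omega,0}$ converges to the exit law from the unit ball of Brownian motion with covariance $a$.
\end{enumerate}
The constants may depend on $\mu$ and $\theta$.
\end{theorem}

If $\mu$ is isotropic then $a=I$. For fixed $t$, part b) shows that $\PP(D_{L,t}>2C\psi(t))$ decays faster than every power of $L$. This is the local limit theorem of \cite{BZ}, with a rate in $t$. (The explicit tail $e^{-(\log L)^2}$ of \cite{BB} is not recovered.)

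Some randomness of the drift is needed for a lower bound. Let $\sigma^2=\E|\sum_e\omega_0(e)e|^2$. The hypothesis below holds for any fixed bounded perturbation with nonzero drift, once it is multiplied by a small enough number.

\begin{theorem}\label{sharp}
In the setting of Theorem \ref{main}, assume $\sigma^2\ge\varepsilon^{5/2}$.
\begin{enumerate}
\item[a)] For large $L$, $\E D_{L,L}\ge c\,\psi(L)$ if $d=2,3$, and $\E D_{L,L}\ge c/L$ if $d\ge4$.
\item[b)] If $d=2$ and $\Gamma$ contains the rotation by $\pi/2$, then under $\PP$
\[
\frac{\sqrt{\log L}}{L}\,E_{\omega,0}[X_{\tau_L}]\ \Longrightarrow\ \mathcal N\big(0,\tfrac12I\big).
\]
\end{enumerate}
\end{theorem}

The induction propagates the following object. The constant $C_*$ depends only on $d$.

\begin{definition}\label{def}
A \emph{coarse equation} at scale $L\in\mathbb N$ is a quadruple $(a,\kappa,\alpha,\beta)$ such that:
\begin{enumerate}
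\item[(i)] $a\in\mathcal A$ and the function $\kappa$ are deterministic and $\Gamma$-invariant. Moreover $\kappa$ is supported in $V_L$, has sum one, and $\sum|\kappa|+L^2\sum|\nabla^2\kappa|\le C_*$.
\item[(ii)] $\alpha,\beta$ are random kernels, covariant under translations and $\Gamma$. Their rows at $x$ have sum zero, are supported in $V_L(x)$, and depend only on $\omega$ in $V_L(x)$. Also $\vt(x):=\|\alpha\|(x)+\|\beta\|(x)\le C_*$.
\item[(iii)] If $u$ is $\omega$-harmonic in $V_L(x)$, then
\begin{equation}\label{eq}
-L^2\Delta_a\kappa u(x)=\alpha u(x),\qquad u(x)-\kappa u(x)=\beta u(x).
\end{equation}
\item[(iv)] $\bar\alpha$ annihilates all polynomials of degree at most two.
\end{enumerate}
\end{definition}

Fix an even $p\ge100d$. The \emph{size} of a coarse equation is $\delta=\|\max_{V_L}\vt\|_p$. Its \emph{drift} is $b(x)=L^{-1}\sum_y\alpha(x,y)(y-x)$, and $\tilde b$ is defined in the same way from $\beta$. Both are centered, because $-I\in\Gamma$. Put
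\[
\sV=L^{-d}\sum_y\E[b(0)b(y)^{T}],\qquad v=\tr\sV,\qquad
\mm=\sum_w\sup\big|\E[\alpha^\circ(0,w)F(y)F'(z)]\big|,
\]
where the supremum is over $y,z$ and over the components $F,F'$ of $b$ and $\tilde b$. The matrix $\sV$ is symmetric and nonnegative. By finite-range dependence, $v\le C\delta^2$ and $\mm\le C\delta^3$.

\begin{proposition}\label{step}
There is $C_1=C_1(d,p)$ with the following property. Let $N$ be a large integer, and let $\delta$ be small depending on $p$ and $N$. From a coarse equation at scale $L$ of size $\delta$, with $|a-I|\le3c_0/4$, one can construct a coarse equation at scale $NL$ (marked by primes) with $|a'-a|\le C_N\delta^2$ and the following bounds.
\begin{enumerate}
\item[a)] If $d\ge4$, then $\delta'\le C_1N^{d/p-1}(\log N)\,\delta$.
\item[b)] If $d=3$, then $\delta'\le C_1N^{-1/2}v^{1/2}+N^{-2/3}\delta$ and $|v'-v/N|\le C_N\delta^3$.
\item[c)] If $d=2$, put $\ell=(\log N)/4\pi$ and $\Lambda=\sqrt{\log N}$. Then
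\[
\delta'\le C_1v^{1/2}+\delta/4,\qquad \mm'\le\mm/4+C_1\Lambda\delta^4,\qquad
|v'-v+\lambda\ell v^2|\le C_1(\mm+\Lambda\delta^4)
\]
for some $\lambda\in[1/3,3]$. One can take $\lambda=1/2$ if $\Gamma$ contains the rotation by $\pi/2$. If the construction is applied twice, then $|a''-a'|\le C_N\delta^3$.
\end{enumerate}
\end{proposition}

The point of c) is that $\ell$ is much larger than $\Lambda$. In Sections \ref{s3}--\ref{s5}, $C$ and $O(\cdot)$ depend only on $d$ and $p$, while $C_N$ may also depend on $N$. No constant depends on $L$.

\section{Preliminaries}\label{s3}

In Sections \ref{s3}--\ref{s5} we measure lengths in units of $L$. The lattice becomes $h\Z^d$ with $h=1/L$, and $\int$ means $h^d\sum$. The symbols $\nabla$ and $\Delta_a$ denote difference quotients, convolution kernels are written as densities, and $V_r(x)$ has radius $r$ in the new unit. A \emph{cell} is a unit cube, indexed by $i\in\Z^d$. A random variable is \emph{local at} $x$ if it depends only on $\omega$ within a bounded distance of $x$. Rows of $\alpha,\beta$ at points more than $2$ apart are independent.

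\subsection{Truncated Green functions}

Let $G=G_a$ be the Green function of $-\Delta_a$, or minus the potential kernel if $d=2$.

\begin{lemma}\label{green}
Uniformly in $h\le1$ and $a,a'\in\mathcal A$,
\[
|\nabla^kG_a(x)|\le C_k(h+|x|)^{2-d-k},\qquad |\nabla(G_a-G_{a'})(x)|\le C|a-a'|(h+|x|)^{1-d},
\]
for $k\ge1$, and also for $k=0$ if $d\ge3$. If $d=2$, then $G_I(x)=\mathrm{const}-\frac1{2\pi}\log|x|+O(h^2|x|^{-2})$.
\end{lemma}

The proof is in the appendix. Fix a smooth radial $\zeta$ equal to $1$ for $|x|\le1/2$ and to $0$ for $|x|\ge1$. For $r\ge1$ set
\[
K_r(x)=\zeta(x/r)(G(x)-g_r),\qquad\rho_r=\delta_0+\Delta_aK_r,
\]
where $g_r=0$ if $d\ge3$ and $g_r=G(\lfloor r\rfloor e_1)$ if $d=2$. A \emph{bump of width} $r$ is a function $\varphi$ supported in a ball of radius $2r$ with $|\nabla^k\varphi|\le C_kr^{-d-k}$ for all $k$. By Lemma \ref{green}, $r^{-2}(K_r-K_{r/2})$ is a bump of width $r$ for $r\ge2$, and $\int|K_r|\le C$ for $r\le2$. For $r\ge10$, $\rho_r$ is a bump of width $r$ with integral one, and it vanishes on $V_{r/2-2}$.

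\subsection{Sums of local variables}

\begin{lemma}\label{sums}
a) Let $X_i$ be centered and local at $i$, with $\|X_i\|_p\le c_i$, and let $X=\sum X_i$. Then $\Var X\le C\sum c_i^2$ and $\|X\|_p\le C(\Var X)^{1/2}+C(\sum c_i^3)^{1/3}$.

b) Let $X_{ij}$ be the integral of $S(x,y)g(y)$ over $x$ in cell $i$ and $y$ in cell $j$. Assume $S(x,y)$ is centered and local at $x$, and $g(y)$ is centered and local at $y$. Then $\Var\sum X_{ij}\le C\sum\|X_{ij}\|_2^2$.
\end{lemma}

\begin{proof}
a) A joint cumulant of the $X_i$ vanishes unless all indices are within a bounded distance. So for $2\le k\le p$ the $k$-th cumulant of $X$ is at most $C\sum c_i^k$, which for $k\ge3$ is at most $C(\sum c_i^3)^{k/3}$. Now express $\E X^p$ through the cumulants.

b) Expanding in cumulants shows that $\Cov(X_{ij},X_{kl})=0$ unless $(k,l)$ is within a bounded distance of $(i,j)$ or $(j,i)$.
\end{proof}

\section{The induction step}\label{s4}

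\subsection{The perturbation expansion}

Put $R=N/100$, $K=K_R$, $\rho=\rho_R$ and
\[
\kappa'=\rho\kappa,\qquad A=K\alpha+\beta.
\]
We have $|\nabla^k(\kappa'-\rho)|\le C_kC_*R^{-d-k-1}$. So for large $N$, $\kappa'$ is a bump of width $R$ with constants independent of $C_*$.

Let $u$ be $\omega$-harmonic in $V_{N/2}(x)$. Applying $1-\rho=-K\Delta_a$ to $\kappa u$ and using \eqref{eq}, we get
\begin{equation}\label{basic}
u=\kappa'u+Au,\qquad-\Delta_a\kappa'u=\rho\alpha u\qquad\text{on }V_{N/4}(x).
\end{equation}
Iterating the first identity gives $u=(1+A+A^2)\kappa'u+A^3u$ near $x$. Accordingly we define
\[
\alpha_j=N^2\rho\alpha A^{j-1}\kappa',\quad\beta_j=A^j\kappa'\quad(j=1,2,3),\qquad\alpha_4=N^2\rho\alpha A^3,\quad\beta_4=A^4.
\]
These kernels have range at most $N/10$.

Call $x$ \emph{good} if $\vt\le\delta^{3/4}$ on $V_{N/4}(x)$, and \emph{bad} otherwise. At a good $x$, let $\hat\alpha$ and $\hat\beta$ have the rows of $\sum_j\alpha_j$ and $\sum_j\beta_j$. At a bad $x$, let them have the rows of
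\[
-N^2\Delta_a\kappa'\,\Pi_{V_{N/2}(x)}\qquad\text{and}\qquad(1-\kappa')\,\Pi_{V_{N/2}(x)}.
\]
In both cases $-N^2\Delta_a\kappa'u(x)=\hat\alpha u(x)$ and $(1-\kappa')u(x)=\hat\beta u(x)$. Good rows have norm at most $C_N\delta^{3/4}\le1$. Bad rows have norm bounded by a constant depending only on $d$.

Let $\vt^*=\max_{V_{10N}}\vt$. Then $\|\vt^*\|_p\le CN^{d/p}\delta$, so $\PP(\vt^*>\delta^{3/4})\le C_N\delta^{p/4}$. For $0\le j\le3$, the rows of $\hat\alpha-\sum_{i\le j}\alpha_i$ and $\hat\beta-\sum_{i\le j}\beta_i$ at all points of $V_{5N}$ therefore have norm at most
\begin{equation}\label{rem}
\mathcal R_j=C_N(\vt^*)^{j+1}+C_N1_{\{\vt^*>\delta^{3/4}\}},\qquad\text{where}\quad\|\mathcal R_j\|_4\le C_N\delta^{j+1}.
\end{equation}

It remains to restore (iv). Let $c$ be the matrix $(2N^2)^{-1}\sum_y\E\hat\alpha(0,y)\,yy^T$. Since $\bar\alpha_1$ annihilates quadratic polynomials, \eqref{rem} gives $|c|\le C_N\delta^2$. Put
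\[
Z=1+\frac{\tr c}d,\qquad a'=\frac{a+c}Z,\qquad\alpha'=\frac{\hat\alpha+N^2(\Delta_a-Z\Delta_{a'})\kappa'}Z,\qquad\beta'=\hat\beta.
\]
Then (iii) holds at scale $NL$. So does (iv), because $\E\alpha'$ is even and $c+a-Za'=0$. The kernel added to $\hat\alpha$ is deterministic and even, and has norm at most $C|c|$. Properties (i) and (ii) hold if $C_*$ was chosen large in terms of $d$. Thus $(a',\kappa',\alpha',\beta')$ is a coarse equation.

\subsection{The linear part}

\begin{lemma}\label{lin}
For a bump $\varphi$ of width $r\in[1,N]$ and any $w$,
\[
\Big\|\int\varphi(y)\,\alpha^\circ[\kappa'(\cdot-w)](y)\,dy\Big\|_p\le CN^{-d-1}r^{-d/2}\big(v^{1/2}+\delta r^{-1/3}\big).
\]
\end{lemma}

\begin{proof}
By Taylor's formula, $\alpha^\circ[\kappa'(\cdot-w)](y)$ equals $b(y)\cdot\nabla\kappa'(y-w)$ plus a centered local error of size $C(\vt(y)+\delta)N^{-d-2}$. By Lemma \ref{sums} the error contributes at most $C\delta r^{-d/2}N^{-d-2}$.

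The functions $\phi=N^{d+1}\varphi\,\nabla_k\kappa'(\cdot-w)$ are bumps of width $r$. The covariance of $b$ has range $2$, so
\[
\Var\int\phi\,b_k=\sV_{kk}\int\phi^2+O(\delta^2r^{-d-1}).
\]
Apply Lemma \ref{sums} a), in which $(\sum c_i^3)^{1/3}\le C\delta r^{-2d/3}\le C\delta r^{-d/2-1/3}$.
\end{proof}

Write $K=K_{r_0}+\sum_r(K_r-K_{r/2})$, where $r$ runs over the numbers $2^{-j}R\ge2$ and $r_0\in[1,2)$. The rows of $\alpha\kappa'$ and $\beta\kappa'$ at $y$ have norm at most $C\vt(y)/N$. By (iv), $\|\bar\alpha\kappa'\|\le C\delta N^{-3}$. So on $V_N$, up to rows of norm $C(\vt^*+\delta)/N$, the kernels $\alpha_1$ and $\beta_1$ are sums of terms $r^2\varphi\alpha^\circ\kappa'$. Here $\varphi$ is a bump of width $r$, and each $r$ occurs at most twice.

On a cube $Q$ of side comparable to $r$, the maximum of a function $F$ is at most $C\sum_{k\le d}r^k|Q|^{-1}\int_Q|\nabla^kF|$. Since $r^k\nabla^k\varphi$ is again a bump, the bound of Lemma \ref{lin} also holds for $\max_{x\in Q}|\varphi\alpha^\circ\kappa'(x,w)|$, with the kernel read as a density in $w$. Integrate over $w$, which ranges over a volume $CN^d$, and cover $V_N$ by $C(N/r)^d$ cubes. This gives
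\begin{equation}\label{linear}
\Big\|\max_{V_N}\big(\|\alpha_1\|+\|\beta_1\|\big)\Big\|_p\le CN^{d/p-1}\delta+\frac CN\sum_r\Big(\frac Nr\Big)^{d/p}r^{2-d/2}\big(v^{1/2}+\delta r^{-1/3}\big).
\end{equation}

\subsection{Presence of bad regions}

Let $z$ maximize $\vt$ over $V_{2N}$, and let $s$ be the maximum of $\vt$ over $V_{2N}\setminus V_{10}(z)$.

\begin{lemma}\label{bad}
Every bad $x\in V_N$ satisfies $\|\hat\alpha\|(x)+\|\hat\beta\|(x)\le CN^{-1}(\log N)\,\vt(z)+C_Ns$.
\end{lemma}

\begin{proof}
By the definition of the bad rows and \eqref{basic}, we must bound $N^2\rho\alpha u(x)$ and $Au(x)$ for $u$ that is $\omega$-harmonic in $V_{N/2}(x)$ with $|u|\le1$. If $|z-x|>N/8$, both are at most $C_Ns$.

Otherwise let $o$ be the oscillation of $u$ on $V_{11}(z)$. Then $|\alpha u|+|\beta u|$ is at most $\vt(z)o$ on $V_{10}(z)$, and at most $s$ on the rest of $V_{N/2}(x)$. Hence
\begin{equation}\label{badrow}
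|N^2\rho\alpha u(x)|+|Au(x)|\le C(\log N)\,\vt(z)\,o+C_Ns.
\end{equation}
Let $k\ge30$ be a constant, with $N$ much larger than $k$. Let $w,w'$ be points of the outer boundary of $V_k(z)$. For $y\in V_{10}(z)$, Lemma \ref{green} gives $|K(w-y)-K(w'-y)|\le C(k^{-1}+c_0)$. In the plane this uses that $G_I$ is radial to leading order. By \eqref{basic},
\[
|u(w)-u(w')|\le Ck/N+CC_*(k^{-1}+c_0)\,o+C_Ns.
\]
By the maximum principle for the RWRE, the same bound holds for $o$. Choose $k$ and $c_0$, depending only on $d$, so that $CC_*(k^{-1}+c_0)\le1/2$. Then $o\le C/N+C_Ns$. Insert this in \eqref{badrow} and use $\vt(z)\le C_*$.
\end{proof}

If $V_N$ contains a bad point, then $\vt(z)>\delta^{3/4}$. Cover $V_{2N}$ by $C_N$ unit balls. The maxima of $\vt$ over two balls with centers more than $8$ apart are independent. Summing over such pairs gives
\[
\E\big[s^p;\ \vt(z)>\delta^{3/4}\big]\le C_N\,\delta^p\,\delta^{p/4}.
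\]
At good points the terms with $j\ge2$ have norm at most $C_N\delta^{3/2}$. Altogether, $\delta'$ is at most a constant times the right side of \eqref{linear}, plus $CN^{d/p-1}(\log N)\delta+C_N\delta^{5/4}$. Summing over $r$ proves part a) of Proposition \ref{step}. For $d=2,3$ it gives
\[
\delta'\le CN^{1-d/2}\big(v^{1/2}+N^{-1/3}\delta\big)+C_N\delta^{5/4},
\]
which implies the bounds on $\delta'$ in b) and c).

For stationary finitely dependent fields put $\langle F,F'\rangle=\int\Cov(F(0),F'(y))\,dy$, summed over components for vector fields. Thus $v=\langle b,b\rangle$ and $v'=N^{-d}\langle b',b'\rangle$. The form is nonnegative, since $\langle F,F\rangle$ is the limit of $|Q|^{-1}\Var\int_QF$ over large cubes. It is unchanged when a field is convolved with $\rho$. A field obtained by applying a deterministic convolution with sum zero is null for it.

By \eqref{rem}, $b'$ equals $N\rho b$ up to an error $C_N\delta^2$ in $L^2(\PP)$, and both fields have dependence range at most $2N$. So $|v'-N^{2-d}v|\le C_N\delta^3$, which completes b).

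\section{The critical dimension}\label{s5}

Let $d=2$. We prove the rest of Proposition \ref{step} c). Put $j(y)=\nabla K(y)1_{\{|y|\ge10\}}$. Let $\nu$ be a row supported in $V_1(x)$, with sum zero and first moment $m$, and write $\nu K(y)=\sum_w\nu(w)K(w-y)$. Lemma \ref{green} and Taylor's formula give
\begin{equation}\label{row}
\int_{\text{cell }i}|\nu K|\le\frac{C\|\nu\|}{1+|x-i|},\qquad
\int_{\text{cell }i}\big|\nu K(y)-m\cdot j(x-y)\big|\,dy\le\frac{C\|\nu\|}{(1+|x-i|)^2}.
\end{equation}
For $|x-y|\ge10$ the corresponding pointwise bounds hold. If $\nu$ is a row of $\bar\alpha$, then by (iv) the first bound improves to $C\delta(1+|x-i|)^{-3}$.

We write $S=\alpha K$. Applying $A$ to the identity map gives the centered vector field $\chi=Kb+\tilde b$. The terms of order $1,2,3$ in $Zb'$ are $N\rho b$, $N\rho\alpha\chi$ and $N\rho\alpha A\chi$. Those of order $1,2$ in $\tilde b'$ are $\chi/N$ and $A\chi/N$.

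\subsection{Second-order terms and third moments}

\begin{lemma}\label{quad}
Let $f$ and $\varphi$ be deterministic, with $|\nabla f|\le C$, $|\nabla^3f|\le C/N$ and $\varphi$ finitely supported. Put $\varphi_i=\int_{\text{cell }i}|\varphi|$. Then $\Var\int\varphi\,\alpha Af\le C\Lambda^2\delta^4\sum_i\varphi_i^2$.
\end{lemma}

\begin{proof}
With $g=\alpha f$ we have $|g|\le C\vt$ and $|\bar g|\le C\delta/N$, and
\[
\alpha Af=S^\circ g^\circ+\bar Sg^\circ+S^\circ\bar g+\alpha\beta f+\bar S\bar g.
\]
For the first term, Lemma \ref{sums} b) and \eqref{row} give the bound $C\delta^4\sum_i\varphi_i^2\sum_{|k|\le N}(1+|k|)^{-2}$. For the second, the kernel $\bar S$ has integral norm at most $C\delta$, so Young's inequality and Lemma \ref{sums} a) give $C\delta^4\sum\varphi_i^2$. The next two terms are local fields with $L^2$ norm at most $C\delta^2$. The last is deterministic.
\end{proof}

Lemmas \ref{lin} and \ref{sums} give the first line below. For the second, apply Lemma \ref{quad} with $f$ equal to $N^3\kappa'(\cdot-w)$ or a coordinate, and $\varphi$ equal to $\rho$ or $K$. Here $\sum\rho_i^2\le CN^{-2}$ and $\sum K_i^2\le CN^2$. The remaining term $\beta\chi$ has $L^2$ norm at most $CN\delta^2$ by \eqref{row}.
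\begin{align*}
\sum_w\|\alpha_1^\circ(0,w)\|_4+\|N\rho b(0)\|_4+\|\chi(0)/N\|_4&\le C\delta,\\
\sum_w\|\alpha_2^\circ(0,w)\|_2+\|N\rho\alpha\chi(0)\|_2+\|A\chi(0)/N\|_2&\le C\Lambda\delta^2.
\end{align*}
Expand the three factors in the definition of $\mm'$, where only $y,z\in V_{4N}$ matter. By H\"older's inequality and \eqref{rem}, all terms except the product of the three linear ones total at most $C\Lambda\delta^4+C_N\delta^5$.

In that product, write
\[
\alpha_1^\circ(0,w)=h^2N^2\int\rho(x)\sum_{w'}\alpha^\circ(x,w')\big(\kappa'(w'-w)-\kappa'(x-w)\big)\,dx.
\]
The last bracket is $O(N^{-3})$, and $w$ ranges over a volume $CN^2$. The other two factors are linear combinations of values of $b$ and $\tilde b$, with total weight at most $CN^{-1}\log N$ in each cell. Only cells within a bounded distance of $x$ contribute to the expectation. So this term is at most $CN(N^{-1}\log N)^2\mm\le\mm/8$. Since $Z$ is close to one, the bound on $\mm'$ follows.

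\subsection{The reference matrix}

Let $q(y)=yy^T$. By \eqref{rem}, $c=\frac12\E[\rho\alpha A\kappa'q](0)+O(C_N\delta^3)$. An even convolution with sum zero maps $q$ to a constant, and $\kappa'q-q$ is constant. So we may drop $\rho$ and $\kappa'$, and the term $\bar\alpha\bar Aq$ vanishes. This leaves
\begin{equation}\label{cc}
c=\mathfrak c+O(C_N\delta^3),\qquad\mathfrak c=\tfrac12\E\big[\alpha^\circ(G\alpha^\circ+\beta^\circ)q\big](0).
\end{equation}
In $\mathfrak c$ the expectation is taken inside the spatial sums. Only rows at distance at most $2$ are correlated, and $K-G$ is constant near the origin, which justifies replacing $K$ by $G$. By \eqref{row}, $|\mathfrak c|\le C\delta^2$. Hence $Z=1+O(\delta^2)$ with a constant independent of $N$.

Now consider the same functional $\mathfrak c'$ for the new equation. By \eqref{rem} and Lemma \ref{green}, replacing $\alpha',\beta',a'$ by $\alpha_1,\beta_1,a$ changes it by at most $C_N\delta^3$. Since $G\rho+K=G$, the result is, in the old units,
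\[
\tfrac12\E\big[\rho\alpha^\circ\kappa'\big((G\rho+K)\alpha^\circ+\beta^\circ\big)\kappa'q\big](0)
=\tfrac12\E\big[\alpha^\circ(\kappa'G\alpha^\circ+\kappa'\beta^\circ)q\big](0).
\]
On $V_{10}$ the function $\kappa'$ vanishes and $\kappa'G=\kappa(G-K)$ is constant. The rows of $\alpha^\circ$ have sum zero, so this expression is zero. By \eqref{cc} at the next scale, $|a''-a'|\le C_N\delta^3$.

\subsection{The variance of the drift}

By \eqref{rem},
\begin{equation}\label{vexp}
Z^2v'=v+2\langle b,\alpha\chi\rangle+\langle\alpha\chi,\alpha\chi\rangle+2\langle b,\alpha A\chi\rangle+O(C_N\delta^5).
\end{equation}
In each bracket the leftmost $\alpha$ may be replaced by $\alpha^\circ$, since $\bar\alpha$ produces null fields. Put $\sJ=\int jj^T$. Lemma \ref{green} gives
\begin{equation}\label{J}
\sJ=\ell I+O(\ell|a-I|+1),\qquad j(-y)=-j(y)+O(|y|^{-2}).
\end{equation}

\emph{First bracket.} This is an integral of third moments $\E[b_k(y)\alpha^\circ(0,w)F(z)]$, with $F=b_k$ or $\tilde b_k$. They vanish unless $|y|,|z|\le4$. They also sum to zero over $w$, so we may subtract a constant from $K$ and make its integral over $V_5$ bounded. Therefore $|\langle b,\alpha\chi\rangle|\le C\mm$.

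\emph{Second bracket.} Write $\alpha^\circ\chi=Y+Y'$, where
\[
Y(x)=\int\big(b(x)\cdot j(x-y)\big)\,b(y)\,dy.
\]
By \eqref{row} and Lemma \ref{sums}, $\langle Y',Y'\rangle\le C\delta^4$ and $\langle Y,Y\rangle\le C\Lambda^2\delta^4$. So the bracket equals $\langle Y,Y\rangle+O(\Lambda\delta^4)$.

Let $|y|\ge10$ and $|x'-y'|\ge10$. The moment $\E[b_i(0)b_k(y)b_l(x')b_k(y')]$ vanishes unless $(x',y')$ is within distance $2$, in each entry, of $(0,y)$ or of $(y,0)$. In either case it is a product of two covariances. Shifting the argument of $j$ by a bounded amount changes it by $O(|y|^{-2})$, and $\int(1+|y|)^{-3}dy<\infty$. The first pairing therefore gives $\sum\sJ_{il}\sV_{il}\sV_{kk}$, and the second gives $-\sum\sJ_{il}\sV_{ik}\sV_{kl}$, up to $O(\delta^4)$. Thus
\[
\langle\alpha\chi,\alpha\chi\rangle=v\tr(\sJ\sV)-\tr(\sV\sJ\sV)+O(\Lambda\delta^4).
\]

\emph{Third bracket.} It equals $\sum_k\int\E[b_k(y)\,\alpha^\circ A\chi_k(0)]\,dy$. The product is linear in four random objects:
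\begin{enumerate}
\item the variable $b_k(y)$;
\item the row $\alpha^\circ(0,\cdot)$;
\item a row of $\alpha$ or $\beta$ at some point $x$, coming from $A$;
\item a variable $b_k(z)$ or $\tilde b_k(z)$, coming from $\chi_k$.
\end{enumerate}
All but the third are centered. So the cumulant expansion contains only the partitions $12|34$, $14|23$, $13|24$, $124|3$ and $1234$.

The partition $12|34$ gives zero, because $\E[A^\circ\chi_k]$ is a constant function and is annihilated by the row at $0$. The partition $14|23$ gives zero, because $\int\E[b_k(y)\chi_k(\cdot)]\,dy$ is constant and is annihilated by $A$.

In the other three partitions, $2$ and $4$ share a block, so $|z|\le6$. The region $|x|\le20$ then contributes $O(\delta^4)$ by \eqref{row}. For $|x|>20$ only the product $b_k(y)S^\circ(0,x)S(x,z)b_k(z)$ occurs, and $1234$ vanishes. The partition $124|3$ contains $\bar S(x,z)$, so it is $O(\delta^4\int_{|x|>20}|x|^{-4}dx)=O(\delta^4)$. By \eqref{row}, the partition $13|24$ equals
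\[
\sum_k\int_{|x|>20}\big((\sV j(-x))_k+O(\delta^2|x|^{-2})\big)\big((\sV j(x))_k+O(\delta^2|x|^{-2})\big)\,dx,
\]
where the integrand vanishes for $|x|>N$. Hence $\langle b,\alpha A\chi\rangle=-\tr(\sV\sJ\sV)+O(\delta^4)$.

Insert the three brackets in \eqref{vexp}, and use \eqref{J} and $Z=1+O(\delta^2)$. This gives
\[
v'=v-\ell\big(3\tr\sV^2-v^2\big)+O\big(\ell|a-I|v^2\big)+O(\mm+\Lambda\delta^4).
\]
For a nonnegative $2\times2$ matrix, $3\tr\sV^2-v^2\in[v^2/2,2v^2]$. So $\lambda\in[1/3,3]$ if $c_0$ is small. If $\Gamma$ contains the rotation by $\pi/2$, then $a=I$ and $\sV=(v/2)I$, so $\lambda=1/2$. This completes the proof of Proposition \ref{step}.\qed

\section{Iteration}\label{s6}

We return to the original units. From now on constants may depend on the chosen $N$, unless stated otherwise. At scale $L=1$ we have the coarse equation
\[
a=\operatorname{diag}(2d\,\E\omega_0(e_i)),\qquad\kappa=\delta_0,\qquad\alpha(x,x+e)=2d\,\omega_x^\circ(e),\qquad\beta=0.
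\]
It satisfies $\delta+|a-I|\le C\varepsilon$ and $v=4d^2\sigma^2$.

\begin{lemma}\label{iter}
Fix $p$, with $d/p<1-\theta$ if $d\ge4$, and then a large $N$. Start from a coarse equation with $|a-I|\le c_0/2$ and sufficiently small size. Then Proposition \ref{step} can be applied indefinitely, the matrices $a_n$ converge, and
\[
\delta_n+|a_n-a_\infty|\le C\psi(N^n).
\]
Moreover $\sup_n(\delta_n+|a_n-a_0|)$ tends to zero with the initial size.
\end{lemma}

\begin{proof}
For $d\ge4$ we have $\delta_{n+1}\le N^{-\theta}\delta_n$. For $d=3$, the bound $v\le C\delta^2$ gives $\delta_{n+1}\le N^{-2/5}\delta_n$. It follows that
\begin{equation}\label{v3}
|N^nv_n-v_0|\le C\sum_kN^k\delta_k^3\le C\delta_0^3.
\end{equation}
Returning to Proposition \ref{step} b), we get $\delta_n\le C\delta_0N^{-n/2}$. In both cases $|a_{n+1}-a_n|\le C\delta_n^2$ gives the rest.

For $d=2$ put $B=16C_1^2$ and $B'=4C_1B^2$. Say that $g$ \emph{controls} an equation if
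\[
v\le g,\qquad\delta^2\le Bg,\qquad\mm\le B'\Lambda g^2.
\]
If a small $g$ controls an equation, Proposition \ref{step} c) gives
\begin{equation}\label{flow}
\delta'^2\le\frac{Bg}4,\qquad\mm'\le\frac{B'\Lambda g^2}2,\qquad|v'-v+\lambda\ell v^2|\le C_1(B'+B^2)\Lambda g^2.
\end{equation}
Choose $N$ so large that the last bound is at most $\ell g^2/6$. For small $g$, the map $v\mapsto v-\ell v^2/3$ is increasing on $[0,g]$. So $g'=g-\ell g^2/6$ controls the new equation.

If $\delta_0$ is small, then $g_0=\delta_0$ controls the first equation. Hence $\delta_n^2\le B/(\delta_0^{-1}+\ell n/6)$. Finally $|a_1-a_0|\le C\delta_0^2$ and $|a_{n+1}-a_n|\le C\delta_{n-1}^3$ for $n\ge1$. These bounds are summable, with tail $O(n^{-1/2})$.
\end{proof}

The \emph{first run} is the iteration from scale one with $p=p_0:=100d$ and $\theta=1/2$. It is available for $\varepsilon\le\varepsilon_0(d)$, and we take $a$ to be its limit matrix. Since $\vt\le C_*$, its sizes tend to zero for every $p$. For any $p$ and $\theta$ we can therefore start a \emph{later run} from a sufficiently high scale of the first, with a new $N$.

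For $r\ge8$ define the defect in the mean value property,
\[
\xi(z,r)=\sup\big\{|u(y)-\pi_{V_r(y)}u(y)|:\ y\in V_r(z),\ |u|\le1,\ u\text{ is $\omega$-harmonic in }V_{4r}(z)\big\}.
\]
It is at most $2$ and depends only on $\omega$ in $V_{4r}(z)$.

Take any run, with scales $L_n$, and define $\xi$ using its limit matrix $a_\infty$. Let $L_n\le r<L_{n+1}$. By \eqref{eq}, on $V_{2r+2}(z)$ we have
\[
|u-\kappa_nu|\le\vt_n,\qquad|\Delta_{a_\infty}\kappa_nu|\le L_n^{-2}(\vt_n+C|a_n-a_\infty|).
\]
The mean exit time of the reference walk from $V_r$ is at most $Cr^2$. Dynkin's formula for $\kappa_nu$ gives $\xi(z,r)\le C\max_{V_{3r}(z)}\vt_n+C|a_n-a_\infty|$. Hence
\begin{equation}\label{xi}
\|\xi(z,r)\|_p\le C\psi(r).
\end{equation}
For the first run we also have $\sup_r\E\xi(z,r)\to0$ and $a\to I$ as $\varepsilon\to0$, uniformly in $\mu$. We show below that all runs have the same limit matrix.

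\section{Proof of Theorem \ref{main}}\label{s7}

Let $W(z,R)$ be the variable $D_{R,R}$ for the ball centered at $z$. It depends only on $\omega$ in $V_R(z)$. We may assume that $L$ is large. For a function $f$ put $u=\Pi_Lf$ and $u_0=\pi_Lf$.

\subsection{Coarse graining of the ball}

For $y\in V_L$ with $d_L(y)\ge64$, let $r(y)$ be the largest power of two not exceeding $d_L(y)/8$. For the other $y\in V_L$ let $r(y)=1$. The set $\{y:r(y)=r\}$ is \emph{layer} $r$. Choose a maximal $r$-separated subset $\mathcal Z_r$ of it, so that $|\mathcal Z_r|\le C(L/r)^{d-1}$. Split the layer into pieces contained in the balls $V_r(z)$, $z\in\mathcal Z_r$.

Let $Y_0=x$, and let $Y_{k+1}$ be the exit point of the $a$-walk from $V_{r(Y_k)}(Y_k)$. The chain stops on reaching layer $1$. For any stopping index $k^*$ up to that time,
\begin{equation}\label{chain}
u(x)-u_0(x)=E\sum_{k<k^*}\big(u-\pi_{V_{r(Y_k)}(Y_k)}u\big)(Y_k)+E\,(u-u_0)(Y_{k^*}).
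\end{equation}
Let $w_x(z,r)$ be the expected number of visits of the chain to the piece of $z\in\mathcal Z_r$. These weights are deterministic. The following lemma is proved in the appendix.

\begin{lemma}\label{weights}
For $x\in V_L$, $\sum_zw_x(z,r)\le C\min\{1,(d_L(x)+2)/r\}$. For $x\in V_{L/2}$, $w_x(z,r)\le C(r/L)^{d-1}$.
\end{lemma}

\subsection{Boundary estimates}

The variables $\xi$ only see the interior of the ball. We also need that the RWRE exits near its starting point when it starts near the boundary.

\begin{lemma}\label{escape}
There is $C_2=C_2(d)>1$ with the following property. Let $z\in V_L$ and $\eta\le1/100$. Assume $\max\{1,d_L(z)\}\le\eta R$ and $W(z,R)\le\eta$. Then from any $x\in V_{\eta R}(z)\cap V_L$, the RWRE leaves $V_{R/4}(z)$ strictly before $V_L$ with probability at most $C_2\eta$. The same holds for the $a$-walk, with no assumption on $W$.
\end{lemma}

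\begin{proof}
Choose a unit vector $e$ with $z=|z|e$. Put $s(y)=(z-y)\cdot e/R$ and
\[
P(y)=\frac{|y-z|^2}{R^2}+\frac d{e\cdot ae}\,s(y)(1-s(y)).
\]
Then $\Delta_aP=0$. So $\Pi_{V_R(z)}P$, which is $\omega$-harmonic in $V_R(z)$, is within $C\eta$ of $P$ on $V_{R/2}(z)$.

Stop the walk on leaving $V_{R/4}(z)\cap V_L$. At that time $-3\eta\le s\le1/2$. So $P\ge-C\eta$ there, and $P\ge1/16-C\eta$ if the walk has left $V_{R/4}(z)$. Since $P(x)\le C\eta$, optional stopping proves the claim. For the $a$-walk use $P$ itself.
\end{proof}

Suppose $\max\{1,d_L(z)\}\le r$ and $W(z,r\eta^{-i})\le\eta$ for $i=1,\dots,m$. The strong Markov property then gives
\begin{equation}\label{esc}
P_{\omega,x}\big(|X_{\tau_L}-z|>r\eta^{-m}\big)\le(C_2\eta)^m,\qquad x\in V_r(z).
\end{equation}
The same bound always holds for the $a$-walk. Fix $\eta_0\le1/100$ with $C_2\eta_0\le1/2$, and put $Q(R)=\PP(W(0,R)>\eta_0)$.

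\begin{lemma}\label{two}
For every $\eta>0$ there are $M$ and $C_\eta$, depending only on $\eta$ and $d$, such that for $L\ge64M$,
\[
\PP(W(0,L)>\eta)\le C_\eta\max_{r}\PP\big(\xi(0,r)>1/C_\eta\big)+C_\eta\sup_{L/M\le R\le L/2}Q(R)^2.
\]
The maximum is over $r\in[L/16M,L]$ with $r\ge8$.
\end{lemma}

\begin{proof}
Let $|f|\le1$, $\operatorname{Lip}f\le1/L$ and $x\in V_{L/2}$. Choose $m$ with $2^{2-m}\le\eta/6$, then $M$ much larger than $\eta_0^{-m}$, and put $s=L/M$. Stop the chain when $d_L<s$. By Lemma \ref{weights}, the sum in \eqref{chain} is at most $C\log M$ times the maximum of a bounded number (depending on $M$) of variables $\xi(z,r)$. It is therefore at most $\eta/3$, except on an event accounted for by the first term.

Take a maximal $s$-separated set of points $z\in V_L$ with $d_L(z)<s$. For $1\le i\le m$, call the ball $V_{s\eta_0^{-i}}(z)$ bad if $W(z,s\eta_0^{-i})>\eta_0$. By independence, the second term bounds the probability that two bad balls are disjoint. If no two are, the centers of all bad balls lie in a single ball of radius $2s\eta_0^{-m}$.

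By Lemma \ref{weights}, applied to the last step, the chain stops within distance $s$ of that ball with probability at most $C(\eta_0^{-m}/M)^{d-1}\le\eta/6$. At any other stopping point, \eqref{esc} gives $|u-u_0|\le2\eta_0^{-m}/M+2^{2-m}\le\eta/3$. Since $|u-u_0|\le2$ everywhere, $W(0,L)\le\eta$.
\end{proof}

First take $\eta=\eta_0$, and use \eqref{xi} for the first run. If $\varepsilon$ is small, then $Q(R)=0$ for $R\le64M$, by continuity of the exit law from a finite set. Also the first term of Lemma \ref{two} is then uniformly small. Induction over dyadic ranges gives $Q\le1/(4C_{\eta_0})$ at all scales. Taking upper limits in the lemma then gives $Q(R)\to0$. Applying the lemma with an arbitrary $\eta$, we find that $W(0,L)\to0$ in probability.

Let $\tilde a$ be the limit matrix of a later run, and $\tilde\pi$ its exit kernel. Let $P$ be a quadratic form with $\Delta_aP=0$. The function $\Pi_{16r}P$ is $\omega$-harmonic in $V_{16r}$, and equals $P+o(r^2)$ on $V_{8r}$, in probability. By \eqref{xi} for the later run, $\tilde\pi_rP(0)=o(r^2)$. But $\tilde\pi_rP(0)$ is the constant $\Delta_{\tilde a}P$ times a mean exit time of order $r^2$. So $\Delta_{\tilde a}P=0$ for all such $P$. As the traces agree, $\tilde a=a$.

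Thus \eqref{xi} holds with the matrix $a$ for all $p$ and $\theta$. Lemma \ref{two} now gives, for every $k$,
\[
Q(L)\le C_k\psi(L)^k+o(1)\sup_{L/M\le R\le L/2}Q(R).
\]
Since $\psi(L/M)\le C\psi(L)$, this implies $Q(L)\le C_k\psi(L)^k$. Using the lemma once more,
\begin{equation}\label{Wtail}
\PP(W(0,L)>\eta)\le C_{k,\eta}\,\psi(L)^k\qquad\text{for all }k\text{ and }\eta>0.
\end{equation}

\subsection{Conclusion}

Let $|f|\le1$ and $\operatorname{Lip}f\le1/t$. Define $\gamma$ by $C_2\eta=\eta^\gamma$. Take $\eta$ so small that $\gamma\in[3/4,1)$, and $\gamma>\theta$ if $d\ge4$. For $1\le r\le t$ put $R_i=r\eta^{-i}$ and
\[
\Xi(z,r)=C(r/t)^\gamma+C\sum_{i\ge1:\,R_i\le t}(R_i/t)^\gamma\,1_{\{W(z,R_i)>\eta\}}.
\]
For $r>t$ put $\Xi(z,r)=2$.

If $z\in V_L$ and $d_L(z)\le r$, then $|u-f(z)|$ and $|u_0-f(z)|$ are at most $\Xi(z,r)$ on $V_r(z)$. To see this, let $r'$ be the largest $R_i\le t$ with $W(z,R_i)>\eta$, or $r'=r$ if there is none. By \eqref{esc}, the exit point is farther than $R$ from $z$ with probability at most $C(r'/R)^\gamma$, for all $R\in[r',t]$. Integrate this against the Lipschitz bound for $f$. By \eqref{Wtail},
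\[
\|\Xi(z,r)\|_q\le C_q\big(\min\{1,(r/t)^\gamma\}+\psi(t)^3\big).
\]

Set $\xi(z,1)=2$ and $H(z,r)=\xi(z,r)\,\Xi(z,64r)$. Use \eqref{chain} up to layer $1$, and apply the definition of $\xi$ to $u-f(z)$ near $z$. This gives
\begin{gather}
|u(x)-u_0(x)|\le\sum_r\sum_{z\in\mathcal Z_r}w_x(z,r)H(z,r),\label{final}\\
\|H(z,r)\|_q\le C_q\psi(r)\big(\min\{1,(r/t)^\gamma\}+\psi(t)^3\big).\label{H}
\end{gather}
The variables $H$ do not depend on $f$. So by Lemma \ref{weights},
\[
D_{L,t}\le C\sum_rT_r,\qquad T_r=(r/L)^{d-1}\sum_{z\in\mathcal Z_r}H(z,r).
\]
If $d=2$, the layers $r\ge t$ contribute at most $C_q\psi(t)\log(2L/t)$ in $L^q$, and the others at most $C_q\psi(t)$. This proves a).

If $d\ge3$, the term $\psi(t)^3\le1/t$ can be dropped from \eqref{H}, and $\sum_r\E T_r\le C\psi(t)$. The variable $H(z,r)$ depends only on $\omega$ in $V_{4s}(z)$, where $s=\max\{r,t\}$. Group the points of $\mathcal Z_r$ into $C(L/s)^{d-1}$ cubes of side $s$, and apply Lemma \ref{sums} a) to the cubes. For even $q$ this yields
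\[
\|T_r^\circ\|_q\le C_q(s/L)^{(d-1)/2}\psi(r)\min\{1,(r/t)^\gamma\}.
\]
Since $(d-1)/2\ge1$, the sum over $r$ is at most $C_q\psi(L)$. This proves b).

For c), \eqref{Wtail} and the Borel--Cantelli lemma give $W(0,2^n)\to0$ almost surely. Let $P$ be a polynomial with $\sum a_{ij}\partial_i\partial_jP=0$. Let $2^{n-3}\le L\le2^{n-2}$ and $f=P(\cdot/L)$. Then $\Delta_af=O(L^{-4})$ on $V_{2^n}$, so $\Pi_{2^n}f=f+o(1)$ on $V_{2^{n-1}}$. Optional stopping gives $\Pi_Lf(0)\to P(0)$. The Dirichlet problem on an ellipsoid with polynomial data has a polynomial solution. So such $P$ are dense in the continuous functions on the sphere, and c) follows.\qed

\section{Proof of Theorem \ref{sharp}}\label{s8}

\subsection{Lower bounds}

We use the first run, for which $v_0\ge\varepsilon^{5/2}$ and $\delta_0\le C\varepsilon$. For $d=3$, \eqref{v3} gives $v_n\ge v_0/(2L_n)$ if $\varepsilon$ is small.

For $d=2$ let $n_0=2\lceil5\log(1/\varepsilon)\rceil$. By induction from Proposition \ref{step} c), for $n\le n_0$ we have
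\[
\delta_n\le C\varepsilon,\qquad\mm_n\le C\varepsilon^3,\qquad|v_n-v_0|\le Cn\varepsilon^3=o(v_0).
\]
Here $o(\cdot)$ refers to $\varepsilon\to0$. The recursion for $\delta$ then gives $\delta_n^2\le2C_1^2v_0$ for $n_0/2\le n\le n_0$. The recursion for $\mm$ gives $\mm_{n_0}\le B'\Lambda v_{n_0}^2$. So $v_{n_0}$ controls the equation at step $n_0$.

By \eqref{flow} with $g=v$, if a small $v$ controls an equation, then
\[
v-4\ell v^2\le v'\le v-\ell v^2/6,
\]
and $v'$ controls the next one. Hence $v_n$ controls equation $n$ for all $n\ge n_0$, and $v_n\ge c/\log L_n$ for large $n$.

Let $L_n\le L/8$, and let $u=\Pi_L\iota$, where $\iota$ is a coordinate function. Since $\pi_L\iota=\iota$, we have $|u-\iota|\le2LD_{L,L}$ on $V_{L/2}$. The row of $L_n^2\Delta_{a_n}\kappa_n+\alpha_n$ at $0$ has bounded norm. It annihilates $u$ and maps $\iota$ to a component of $L_nb_n(0)$. Therefore
\[
|b_n(0)|\le C(L/L_n)D_{L,L}.
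\]
Taking $n=0$ gives $\E D_{L,L}\ge c/L$ in every dimension. For $d=2,3$ take the largest admissible $n$, and use $v_n\le C\E|b_n(0)|^2$. This gives $\|D_{L,L}\|_2\ge c\psi(L)$. Since $\|D_{L,L}\|_4\le C\psi(L)$, H\"older's inequality proves a).

\subsection{The Gaussian limit}

Now $d=2$, $a=I$ and $\sV=(v/2)I$. The constants $B,B'$ do not depend on $N$, and control is preserved when $N$ is increased. So for any large $N$ we may start a later run, with $p=p_0$, in which $v_n$ controls equation $n$ for all $n$. By \eqref{flow} with $\lambda=1/2$,
\begin{equation}\label{vlim}
\limsup_{n\to\infty}|v_n\log L_n-8\pi|\le C/\Lambda .
\end{equation}
Here and in the rest of the proof, constants do not depend on this $N$ or on $M$ below.

Fix a large $M_0$. Given $L$, choose $n$ with $M=L/L_n\in[M_0,NM_0)$. We use the equation at scale $L_n$ and the conventions of Section \ref{s3}. Write $\psi=\psi(L)$. For large $L$ we have $\delta\le C\psi$.

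Fix a unit vector $e$. Let $\iota(y)=e\cdot y$, $u=\Pi_{V_M}\iota$ and $w=u-\iota$. Then $w(0)/M$ is the component along $e$ of $E_{\omega,0}[X_{\tau_L}]/L$ in the original units.

We need two bounds on $w$. First, $\Pi_{V_{4M}}\iota$ is $\omega$-harmonic and within $CMD_{4L,4L}$ of $\iota$ on $V_{2M}$. The maximum principle gives $\|\sup|w|\|_2\le CM\psi$.

Second, apply \eqref{final} and \eqref{H} with $t=L$, together with the first bound of Lemma \ref{weights}. Use $\gamma\ge3/4$ and $\psi(r)\le C\psi\,(L/r)^{1/4}$. For $y\in V_M$ with $|y|\ge M-3$ we get
\[
\E|w(y)|\le CM\psi\sum_r\min\Big\{1,\frac L{Mr}\Big\}\Big(\frac rL\Big)^{1/2}+CM\psi^2\le CM^{1/2}\psi+CM\psi^2 .
\]

Let $U=V_{M-3}$, with Green function $G_U$. By \eqref{eq}, $-\Delta_I\kappa w=e\cdot b+\alpha w$ on $U$, and $w=\kappa w+\beta u$ on $U$ and its boundary. Consequently
\[
w(0)=\int G_U(0,y)\,e\cdot b(y)\,dy+G_U\alpha w(0)+\pi_Uw(0)+(1-\pi_U)\beta u(0).
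\]
The last three terms have $L^1(\PP)$ norm at most $CM^3\psi^2+CM^{1/2}\psi$. After division by $M\psi$, this is $O(M_0^{-1/2})$ as $L\to\infty$.

By Lemma \ref{green}, $G_U(0,y)=\frac1{2\pi}\log(M/|y|)+O(1/|y|)$ for $1\le|y|\le M$. So the first term has variance
\[
\frac v2\int G_U(0,y)^2dy+O(\delta^2M)=\frac{vM^2}{16\pi}\big(1+O(1/M)\big).
\]
By \eqref{vlim}, for large $L$ this equals $(M^2/2\log L)(1+O(1/\Lambda+1/M))$.

The first term is a sum over cells of centered local variables, whose third absolute moments total at most $C\delta^3M^2$. For a finitely dependent field, the Kolmogorov distance between the normalized sum and the standard normal law is at most a constant times the sum of the normalized third absolute moments \cite{CS}. Since $\delta^2\le Bv$, this distance is $O(1/M)$. Let $L\to\infty$, and then $M_0,N\to\infty$. As $e$ was arbitrary, b) follows.\qed

\appendix
\section{Proofs of the random walk estimates}

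\begin{proof}[Proof of Lemma \ref{green}]
By scaling take $h=1$. The symbol $s_a$ of $-\Delta_a$ is smooth and even on the torus, and $s_a(y)\ge c|y|^2$ uniformly in $a$. The weights $w_a$ are Lipschitz in $a$. Hence for every $m$,
\[
|\partial^m(1/s_a)|\le C_m|y|^{-2-m},\qquad|\partial^m(1/s_a-1/s_{a'})|\le C_m|a-a'|\,|y|^{-2-m}.
\]
Split the Fourier integral for $\nabla^kG_a$ smoothly into shells $|y|\asymp1/r$, with $r\ge1$ dyadic. After integration by parts, each shell contributes at most $C_{k,m}r^{2-d-k}(1+|x|/r)^{-m}$. Summing over $r$ gives the first bound, and the second is proved in the same way. The expansion of $G_I$ is the classical one for the potential kernel \cite[Section 4.4]{LL}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{weights}]
The ball lies in a half-space whose boundary is at distance $d_L(y)$ from $y$. Optional stopping for the distance to that boundary shows that the $a$-walk from $y$ reaches $\{d_L\ge r\}$ before $\tau_L$ with probability at most $(d_L(y)+2)/r$.

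From any point with $d_L\le20r$, the walk leaves $V_L$ within time $r^2$ with probability at least $c$. So its expected total time at such points is at most $Cr^2$. For $r\ge8$, a step of the chain from the piece of $z$ takes expected time at least $cr^2$, all spent in $V_{2r}(z)$. These three facts prove the first bound, which is trivial for $r=1$.

For the second bound we may assume $r\le L/100$. The Green function of the ball is symmetric and equals $g(x,y)=G(y-x)-E_yG(X_{\tau_L}-x)$. By Lemma \ref{green} it is at most $CL^{2-d}$ if $|x|\le L/2$ and $|y|\ge2L/3$. The first paragraph then gives $g(x,y)\le C(d_L(y)+2)L^{1-d}$ for $d_L(y)\le L/4$. Sum over $y\in V_{2r}(z)$ and divide by $cr^2$. For $r=1$, use that the probability of visiting $y$ is at most $Cg(x,y)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABK} Armstrong, S., Bou-Rabee, A. and Kuusi, T., Superdiffusive central limit theorem for a Brownian particle in a critically-correlated incompressible random drift. Preprint (2024).
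\bibitem{AS} Armstrong, S. and Smart, C., Quantitative stochastic homogenization of convex integral functionals. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{49} (2016), 423--481.
\bibitem{Baur} Baur, E., An invariance principle for a class of non-ballistic random walks in random environment. \emph{Probab. Theory Related Fields} \textbf{166} (2016), 463--514.
\bibitem{BB} Baur, E. and Bolthausen, E., Exit laws from large balls of (an)isotropic random walks in random environment. \emph{Ann. Probab.} \textbf{43} (2015), 2859--2948.
\bibitem{BSZ} Bolthausen, E., Sznitman, A.-S. and Zeitouni, O., Cut points and diffusive random walks in random environment. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{39} (2003), 527--555.
\bibitem{BZ} Bolthausen, E. and Zeitouni, O., Multiscale analysis of exit distributions for random walks in random environments. \emph{Probab. Theory Related Fields} \textbf{138} (2007), 581--645; arXiv:math/0607192.
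\bibitem{BK} Bricmont, J. and Kupiainen, A., Random walks in asymmetric random environments. \emph{Comm. Math. Phys.} \textbf{142} (1991), 345--420.
\bibitem{BGM} Brydges, D., Guadagni, G. and Mitter, P. K., Finite range decomposition of Gaussian processes. \emph{J. Stat. Phys.} \textbf{115} (2004), 415--449.
\bibitem{CHT} Cannizzaro, G., Haunschmid-Sibitz, L. and Toninelli, F., $\sqrt{\log t}$-superdiffusivity for a Brownian particle in the curl of the 2d GFF. arXiv:2106.06264.
\bibitem{CS} Chen, L. H. Y. and Shao, Q.-M., Normal approximation under local dependence. \emph{Ann. Probab.} \textbf{32} (2004), 1985--2028.
\bibitem{DL} Derrida, B. and Luck, J. M., Diffusion on a random lattice: weak-disorder expansion in arbitrary dimension. \emph{Phys. Rev. B} \textbf{28} (1983), 7183--7190.
\bibitem{F1} Fehrman, B., Exit laws of isotropic diffusions in random environment from large domains. arXiv:1601.06317.
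\bibitem{F2} Fehrman, B., On the exit time and stochastic homogenization of isotropic diffusions in large domains. arXiv:1602.08664.
\bibitem{Fisher} Fisher, D. S., Random walks in random environments. \emph{Phys. Rev. A} \textbf{30} (1984), 960--964.
\bibitem{Lawler} Lawler, G. F., Weak convergence of a random walk in a random environment. \emph{Comm. Math. Phys.} \textbf{87} (1982), 81--87.
\bibitem{LL} Lawler, G. F. and Limic, V., \emph{Random Walk: A Modern Introduction}. Cambridge University Press (2010).
\bibitem{Luck} Luck, J. M., Diffusion in a random medium: a renormalization group approach. \emph{Nuclear Phys. B} \textbf{225} (1983), 169--184.
\bibitem{SZ} Sznitman, A.-S. and Zeitouni, O., An invariance principle for isotropic diffusions in random environment. \emph{Invent. Math.} \textbf{164} (2006), 455--567.
\end{thebibliography}

\end{document}
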